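\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pf}{\noindent\textsc{Proof:} }

\title{Every topologically non-trivial equivariant wave map blows up in supercritical dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study equivariant wave maps from $\R^{1+d}$, $d\geq3$, to a closed rotationally symmetric manifold, for instance the sphere. The data are smooth, constant outside a ball, and of any size.

We prove that the solution either blows up before a time fixed by the energy and the radius of the ball, or is global and scatters. No bound on a critical norm is assumed. As a consequence, all such data of non-zero degree blow up in finite time.

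In dimension $3$ the support condition can be dropped: the lifespan of a smooth solution of non-zero degree is at most a constant times its energy.
\end{abstract}

\section{Introduction}

\subsection{The geometric setting}

\subsubsection{The target}

Let $N$ be a closed manifold which, away from two poles, has coordinates $(\phi,\chi)\in(0,\bar\phi)\times\mathbb{S}^{M-1}$ and metric
$$
d\phi^2+g(\phi)^2d\chi^2 .
$$
Since $N$ is smooth, $g$ extends to a smooth function on $\R$, odd about $0$ and about $\bar\phi$, with $g'(0)=-g'(\bar\phi)=1$. We let $\phi$ run over $\R$, along a closed meridian, so that the poles correspond to $\bar\phi\,\mathbb{Z}$. Nothing is assumed about the curvature of $N$ or about its equators.

\subsubsection{Equivariant maps}

Fix $d\geq3$ and an eigenmap $\chi:\mathbb{S}^{d-1}\to\mathbb{S}^{M-1}$. Its components are spherical harmonics of some degree $\ell\geq1$, and we put $k=\ell(\ell+d-2)$. As in~\cite{CSTZ,Ge}, we consider the maps
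$$
R_\chi\phi:\;(r,\omega)\longmapsto(\phi(r),\chi(\omega)).
$$
The main example is the corotational one: $N=\mathbb{S}^d$, $g=\sin$, $\chi=Id$.

\subsection{Wave maps}

\subsubsection{The Cauchy problem}

The map $u=R_\chi\phi(t,\cdot)$ is a wave map when
$$
(EWM)\qquad \phi_{tt}-\phi_{rr}-\frac{d-1}{r}\phi_r+\frac{k}{r^2}g(\phi)g'(\phi)=0,\qquad(\phi,\phi_t)(0)=(\phi_0,\phi_1).
$$
Data and solutions are called smooth if they are smooth as maps into $N$. Smooth data which are constant outside a ball have a smooth solution on a maximal interval $[0,T)$. If $T<\infty$, the first derivatives of $u$ are unbounded, and we say that $u$ blows up (see~\cite{STZ,SS}). The conserved energy is
$$
E=\frac12\int_0^\infty\Big(\phi_t^2+\phi_r^2+\frac{k}{r^2}g(\phi)^2\Big)r^{d-1}dr .
$$
It has the dimension of a length to the power $d-2$, so the equation is supercritical.

\subsubsection{Known singularities}

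Shatah~\cite{Sh} found the first blow-up solutions, which are self-similar; see also~\cite{STZ,CSTZ,BB}. Germain~\cite{Ge} proved, for a natural class of targets in dimension $3$, that a smooth self-similar profile exists precisely when the equator map is not the unique minimizer of the Dirichlet energy. For the sphere, the stability of the simplest profile is now well understood: see~\cite{Do,CDX,Gl}, and~\cite{DM} for perturbations without symmetry. Singularities which are not self-similar were constructed for $d\geq7$ in~\cite{GIN}.

All these theorems concern special solutions and their neighborhoods.

\subsubsection{Arbitrary data}

For a smooth solution, $\phi(t,0)$ is a pole, and so is $\phi_\infty=\phi(t,\infty)$ if the energy is finite. Neither depends on $t$. We call the data \emph{topologically non-trivial} if
$$
\phi_0(0)\neq\phi_\infty .
$$
This includes all corotational maps of non-zero degree.

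Such a solution cannot disperse. By Derrick's scaling argument, it has no static solution to converge to. One therefore expects it to collapse. This agrees with the numerical study of Bizo\'n, Chmaj and Tabor~\cite{BCT} in dimension $3$, where solutions were seen either to disperse or to blow up. For the harmonic map heat flow, topological criteria for blow-up go back to Coron and Ghidaglia~\cite{CG} and to Chen and Ding~\cite{CD}.

For wave maps, one has to exclude solutions which oscillate forever or concentrate in infinite time. The energy gives no control at small scales, and the virial identity has no sign. The closest result we know is due to Dodson and Lawrie~\cite{DL}: a corotational wave map from $\R^{1+3}$ to $\mathbb{S}^3$ is global and scatters \emph{if its critical Sobolev norm stays bounded}. This leaves open whether every global solution scatters, and whether non-trivial topology forces a singularity. We answer both questions.

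\section{Statement of the results}

Unless otherwise stated, constants depend only on $d$, $\ell$ and $N$. We write
$$
\psi=\phi-\phi_\infty,\qquad\Psi(t,x)=\psi(t,|x|)\,\chi(x/|x|)\in\R^M .
$$
Where $\psi$ is small, $\Psi$ represents $u$, up to a sign, in normal coordinates at the pole $\phi_\infty$. We say that the solution \emph{scatters} if there is a finite energy solution $\Psi_{lin}$ of the free wave equation such that $\|\nabla_{t,x}(\Psi-\Psi_{lin})(t)\|_{L^2}\to0$ as $t\to\infty$.

\subsection{The case of any dimension $d\geq3$}

\begin{theo}\label{main}
There is a constant $C$ with the following property. Consider smooth data of energy $E$, equal to $(\phi_\infty,0)$ for $r\geq R_0$, and set
$$
R=\max\big(R_0,E^{\frac1{d-2}}\big).
$$
Then one of the following holds.

\medskip
(i) The solution blows up at a time $T\leq CR$.

\medskip
(ii) The solution is global, $\|\psi(t)\|_{L^\infty}\to0$ as $t\to\infty$, and the solution scatters.
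\end{theo}

Since $\psi(t,0)$ is constant, $(ii)$ is impossible for non-trivial data.

\begin{cor}\label{topo}
If in addition $\phi_0(0)\neq\phi_\infty$, the solution blows up at a time $T\leq CR$. In particular, for every $d\geq3$, all smooth corotational data with values in $\mathbb{S}^d$ which are constant outside a ball and have non-zero degree blow up, in both time directions.
\end{cor}

Survival up to a given time is an open condition. This gives a second consequence.

\begin{cor}
Among the data which equal $(\phi_\infty,0)$ outside a fixed ball, those with a global solution form an open set for the $\mathcal{C}^\infty$ topology. Hence the data at the threshold of blow-up themselves blow up in finite time.
\end{cor}

Corollary~\ref{topo} fails for $d=2$, because of harmonic maps. It also fails without decay at infinity: $2\arctan\big(r/(\sqrt{d-2}\,t)\big)$ is a smooth corotational solution for $t>0$ (see~\cite{BB,BD}), of infinite energy.

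\bigskip

Theorem~\ref{main} follows from two propositions. Let $E(t,\rho)$ denote the energy in $\{r\leq\rho\}$ at time $t$.

\begin{prop}\label{eventual}
For each $\eta>0$ there is $C_\eta$ such that, in the setting of Theorem~\ref{main},
$$
E(t,\rho)\leq\eta^2\rho^{d-2}\qquad\mbox{for all $\rho>0$ and $C_\eta R\leq t<T$.}
$$
\end{prop}

\begin{prop}\label{small}
There is $\delta_1>0$ such that, in the setting of Theorem~\ref{main}, if $|\psi|\leq\delta_1$ on $[t_1,T)\times[0,\infty)$ for some $t_1<T$, then $T=\infty$. If moreover $\|\psi(t)\|_{L^\infty}\to0$, the solution scatters.
\end{prop}

The heart of the matter is Proposition~\ref{eventual}, which is proved in Section~\ref{proofeventual}. The argument runs as follows.
\begin{itemize}
\item Suppose that energy is concentrated at some scale, at a late time. We move backwards in time and to larger scales as long as we find concentration. This stops before the initial time is reached.
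\item Rescaling at the last point gives in the limit a solution defined for all $t\leq0$, which is small for $r\geq2$ and receives no radiation. Such a solution decays in space (Section~\ref{noincoming}), so it has only a finite amount of energy to emit.
\item In the far past it is therefore close to a solution which does not radiate at all. Such a solution is static, hence zero (Section~\ref{rigidity}).
\item So there was no energy in the far past, and none has come in since. This contradicts the concentration at $t=0$.
\end{itemize}

\subsection{The case of dimension $3$}

When $d=3$ the energy is a length. It then bounds the total time which a solution can spend away from the vacuum.

\begin{theo}\label{dim3}
Let $d=3$. For each $\delta>0$ there is $C_\delta$ such that every smooth solution of finite energy $E$ on a time interval $I$ satisfies
$$
\big|\{t\in I:\ \|\phi(t)-\phi_\infty\|_{L^\infty}>\delta\}\big|\leq C_\delta E .
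$$
In particular, a topologically non-trivial solution has $|I|\leq CE$.
\end{theo}

This is proved in Section~\ref{proofdim3}. It shows that the criterion of~\cite{Ge} decides whether a smooth self-similar profile exists, but not whether singularities form. Consider the ellipsoid with semi-axes $1,\dots,1,a$ and equator $\phi^*$. There $g(\phi^*)^2-g(\phi)^2\leq(\phi-\phi^*)^2/a^2$. If $a^2>4k$, Hardy's inequality shows that the equator map is the unique minimizer, so by~\cite{Ge} there is no smooth profile. Yet all non-trivial data blow up.

\subsection{Sources and limits of the method}

The principle that a solution which does not radiate is static comes from the channels of energy of Duyckaerts, Kenig and Merle~\cite{DKM}. It was applied to wave maps in~\cite{KLS,DL}. Our proof of it is different, and covers odd and even $d$ at once. The choice of the point of rescaling is a doubling argument in the manner of~\cite{PQS}. Commuting with powers of $r^2(\partial_t+\partial_r)$ is taken from~\cite{AAG}. The use of a maximal function in Section~\ref{proofdim3} follows the proof of the radial $L^2_tL^\infty_x$ estimate in~\cite{KM}.

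Equivariance is essential in our proofs. The constants are obtained by compactness, and we do not describe the singularity.

\section{Notations and basic identities}

Put $F(\psi)=\frac k2g(\phi_\infty+\psi)^2\geq0$ and $f=F'$. Only two functions $F$ can occur, one for each pole. The function $f$ is odd and is bounded together with all its derivatives. Moreover
$$
f(\psi)=k\psi+Z(\psi),\qquad Z(\psi)=O(\psi^3).
$$
We set
$$
m=\frac{d-1}2\geq1,\qquad L=\ell+m-1\geq1,\qquad\kappa=L(L+1)=m(m-1)+k,
$$
and $\partial_\pm=\partial_t\pm\partial_r$. In terms of $w=r^m\psi$, the equation reads
\begin{equation}\label{eqw}
\partial_-\partial_+w=-Y,\qquad Y=r^{m-2}\big(m(m-1)\psi+f(\psi)\big)=\frac{\kappa w}{r^2}+r^{m-2}Z(\psi).
\end{equation}
The lines $t-r=const$ are called outgoing rays, and the lines $t+r=const$ incoming rays.

For a smooth solution, the balance of energy gives
\begin{align}
\frac d{dt}E(t,\rho+t)&=r^{d-1}\Big(\frac12(\partial_+\psi)^2+\frac{F(\psi)}{r^2}\Big)\Big|_{r=\rho+t},\label{cone}\\
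\frac d{dt}E(t,\rho)&=\frac{\rho^{d-1}}4\Big((\partial_+\psi)^2-(\partial_-\psi)^2\Big)\Big|_{r=\rho}.\label{cylinder}
\end{align}
With $V(t)=\int_0^\rho\psi_t\,(r\psi_r+m\psi)\,r^{d-1}dr$, integration by parts gives the virial identity
\begin{equation}\label{virial}
\begin{split}
E(t,\rho)=-V'(t)&+\Big(\frac{\rho^d}2(\psi_t^2+\psi_r^2)+m\rho^{d-1}\psi\psi_r-\rho^{d-2}F(\psi)\Big)\Big|_{r=\rho}\\
&+\int_0^\rho\big((d-1)F(\psi)-m\psi f(\psi)\big)r^{d-3}dr .
\end{split}
\end{equation}
We shall also use d'Alembert's formula with $r$ as the evolution variable: for $r<\rho$,
\begin{equation}\label{sideways}
\begin{split}
w(t,r)={}&\frac{w(t-\rho+r,\rho)+w(t+\rho-r,\rho)}2-\frac12\int_{t-\rho+r}^{t+\rho-r}w_r(t',\rho)\,dt'\\
&+\frac12\int_r^\rho\int_{|t'-t|<r'-r}Y(t',r')\,dt'\,dr' .
\end{split}
\end{equation}

\begin{lem}\label{amplitude}
Let $\eta$ be small enough and $\rho_0>0$. If $\psi(t,r)\to0$ as $r\to\infty$ and $E(t,\rho)\leq\eta^2\rho^{d-2}$ for all $\rho\geq\rho_0$, then $|\psi(t,r)|\leq C\eta$ for $r\geq\rho_0$.
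\end{lem}

\pf On $[r,2r]$ the oscillation of $\psi$ is $O(\eta)$, and $F(\psi)=O(\eta^2)$ at some point. So $\psi(t,r)$ is within $C\eta$ of $\bar\phi\,\mathbb{Z}$ for all $r\geq\rho_0$. By continuity, the nearest point of $\bar\phi\,\mathbb{Z}$ does not depend on $r$, hence it is $0$. $\blacksquare$

\section{Solutions which receive no radiation}\label{noincoming}

\subsection{Regularity along outgoing rays}

For $n\geq3$, let $\mathcal{D}_n=\{(t,r):\ r>2,\ -nr<t\leq0\}$.

\begin{lem}\label{regularity}
Let $\psi$ be a smooth solution on the closure of $\mathcal{D}_n$, vanishing outside a bounded set, with $|\psi|\leq\delta\leq1$. Then for all $j$,
$$
|\partial_+^j\psi|\leq C_j\,\delta\,r^{-j}\qquad\mbox{if $r\geq\frac52$ and $-\frac{nr}2\leq t\leq0$,}
$$
where $C_j$ depends neither on $n$ nor on $\psi$.
\end{lem}

\pf Let $s=\min\big(r-2,\frac{t+nr}{n+1}\big)$, so that $0<s\leq r$ on $\mathcal{D}_n$. For $\sigma\geq0$,
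$$
s(t-\sigma,r-\sigma)=s(t,r)-\sigma,\qquad s(t-\sigma,r+\sigma)\geq s(t,r)+\frac\sigma2 .
$$
Fix an integer $J\geq m+1$, and let $\Lambda\geq1$ be the smallest number such that
$$
|\partial_+^{J+1}w|\leq\delta\Lambda^{J+1}r^ms^{-J-1}\qquad\mbox{on }\mathcal{D}_n .
$$
Interpolate with $|w|\leq\delta r^m$ on the segments $\{(t-\sigma,r-\sigma):0\leq\sigma\leq s/2\}$. This gives $|\partial_+^j\psi|\lesssim\delta\Lambda^js^{-j}$ for $j\leq J+1$. By the chain rule,
$$
|\partial_+^JY|\lesssim\delta\Lambda^Jr^{m-2}s^{-J}.
$$
Since $\psi$ vanishes far away, (\ref{eqw}) yields
$$
\partial_+^{J+1}w(t,r)=-\int_0^\infty\partial_+^JY(t-\sigma,r+\sigma)\,d\sigma .
$$
Using $s\leq r$ and $J\geq m+1$, we deduce
$$
|\partial_+^{J+1}w|\lesssim\delta\Lambda^J\int_0^\infty(r+\sigma)^{m-2}(s+\sigma)^{-J}d\sigma\lesssim\delta\Lambda^Jr^ms^{-J-1}.
$$
Hence $\Lambda\lesssim1$. Finally $s\geq r/5$ in the region of the statement. $\blacksquare$

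\subsection{Decay in space}

The bound $|\psi|\leq\delta$ allows $w$ to grow like $r^m$. Regularity along outgoing rays improves this a great deal. Let $J_0=\lceil L\rceil+1$.

\begin{lem}\label{decay}
There is $\delta_0>0$ with the following property. Let $\psi$ solve~(\ref{eqw}) on $\{t\leq0,\ r\geq3\}$. Assume that for $0\leq j\leq J_0+1$ the function $\partial_+^j\psi$ is continuous and $|\partial_+^j\psi|\leq\delta_0r^{-j}$. Then
$$
|w|+r|\partial_+w|\leq Cr^{1/4}.
$$
\end{lem}

\pf Write $J=J_0$ and $\delta=\delta_0$. Put
$$
\Phi_j=(r^2\partial_+)^jw,\qquad N_j=(r^2\partial_+)^j\Big(\frac{Z(\psi)}\psi\,w\Big),\qquad c_j=j(j+1)-\kappa .
$$
Then
\begin{equation}\label{ladder}
\partial_-\Phi_{j+1}+\frac{2j+2}r\,\Phi_{j+1}=c_j\Phi_j-N_j .
\end{equation}
Indeed, for $j=0$ this is~(\ref{eqw}). One passes from $j$ to $j+1$ by applying $r^2\partial_+$ and using
$$
r^2\partial_+\partial_-\Phi_{j+1}=\partial_-\Phi_{j+2}+\frac2r\Phi_{j+2},\qquad r^2\partial_+\frac{\Phi_{j+1}}r=\frac{\Phi_{j+2}}r-\Phi_{j+1}.
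$$
The left-hand side of~(\ref{ladder}) equals $r^{2j+2}\partial_-(r^{-2j-2}\Phi_{j+1})$. By assumption $|\Phi_j|\lesssim r^{j+m}$ for $j\leq J+1$, and $J+1>m$. So we may integrate from infinity along incoming rays:
\begin{equation}\label{in}
\Phi_{J+1}(t,r)=r^{2J+2}\int_r^\infty(c_J\Phi_J-N_J)(t+r-r',r')\,\frac{dr'}{r'^{\,2J+2}} .
\end{equation}
Along outgoing rays,
\begin{equation}\label{out}
\Phi_j(t,r)=\Phi_j(t-r+3,3)+\int_3^r\Phi_{j+1}(t-r+r',r')\,\frac{dr'}{r'^{\,2}} ,
\end{equation}
and the first term on the right is $O(1)$.

For $\mu>0$ let $\omega=r^{1/4}+\mu r^m$ and $X=\sup|\Phi_J|/(r^J\omega)$, which is finite. By~(\ref{out}),
\begin{equation}\label{lower}
|\Phi_j|\lesssim(1+X)r^j\omega\qquad\mbox{for }0\leq j\leq J .
\end{equation}
Since $|(r^2\partial_+)^i(Z(\psi)/\psi)|\lesssim\delta r^i$, Leibniz' rule gives $|N_J|\lesssim\delta(1+X)r^J\omega$.

Note that $c_J>0$. If $r^{J+\beta}$ is inserted in~(\ref{in}) in place of $\Phi_J$, and the result in~(\ref{out}), the linear term returns at most $\theta_\beta r^{J+\beta}$, where
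$$
\theta_\beta=\frac{c_J}{(J+1-\beta)(J+\beta)}=\frac{J(J+1)-\kappa}{J(J+1)-\beta(\beta-1)} .
$$
Both $\theta_{1/4}$ and $\theta_m$ are less than $1$, the latter because $\kappa-m(m-1)=k>0$. Therefore
$$
X\leq C+\big(\max(\theta_{1/4},\theta_m)+C\delta\big)X .
$$
If $\delta$ is small, $X\leq C$ uniformly in $\mu$. Letting $\mu\to0$ in~(\ref{lower}), for $j=0,1$, proves the lemma. $\blacksquare$

\section{Solutions which do not radiate}\label{rigidity}

\subsection{They are static}

\begin{prop}\label{static}
Let $0\leq r_0<3$, and let $\psi$ be a continuous solution of~(\ref{eqw}) on $\R\times(r_0,\infty)$. Assume that for $r\geq3$ we have $|w|\leq Cr^{1/4}$ and
\begin{equation}\label{nonrad}
\partial_\pm w(t,r)=\mp\int_0^\infty Y(t\mp\sigma,r+\sigma)\,d\sigma .
\end{equation}
Then $\psi$ does not depend on $t$, and $\psi$ and $r\psi_r$ tend to $0$ as $r\to\infty$.
\end{prop}

\pf In this proof the constants $C_j$ may depend on $\psi$.

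\medskip
\emph{Step 1: time derivatives are small.} By~(\ref{nonrad}),
\begin{equation}\label{wt}
w_t(t,r)=\frac12\int_0^\infty\big(Y(t+\sigma,r+\sigma)-Y(t-\sigma,r+\sigma)\big)\,d\sigma .
\end{equation}
Differentiating, we find by induction that $\partial_t^jw$ is continuous and $O(r^{1/4-j})$ for $r\geq3$. Hence on $\{r\geq\rho\}$, for $\rho\geq3$,
$$
|\partial_t^j\psi|\leq C_j\,\epsilon\,r^{-j},\qquad\epsilon=\rho^{-3/4}.
$$
Let $\omega(r)>0$ be any weight such that $r^{-1/4}\omega$ is non-increasing, and put
$$
A_j=\sup_{t\in\R,\ r\geq\rho}\frac{r^j|\partial_t^jw|}{\omega(r)} .
$$
By the chain rule,
\begin{equation}\label{Zbound}
r^m|Z(\psi)|\leq C_0\epsilon A_0\,\omega,\qquad r^{m+j}|\partial_t^jZ(\psi)|\leq C_j\epsilon\max_{1\leq i\leq j}A_i\ \omega\quad(j\geq1).
\end{equation}
Also $\int_r^\infty\omega(r')r'^{\,-j-2}dr'\leq\omega(r)r^{-j-1}/(j+\frac34)$. So~(\ref{wt}) gives $A_1\leq C_0A_0$, and
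\begin{equation}\label{rec}
A_{j+1}\leq\frac\kappa jA_j+C_j\epsilon\max_{1\leq i\leq j}A_i\qquad(j\geq1).
\end{equation}
Consequently $A_{J+1}\leq(\kappa^J/J!+C_J\epsilon)A_1$ for every $J$. Now use Kolmogorov's inequality on the line,
$$
\|y'\|_\infty\leq\frac\pi2\,\|y\|_\infty^{1-1/J}\,\|y^{(J)}\|_\infty^{1/J},
$$
with $y=w_t(\cdot,r)$. It gives
$$
A_2\leq\frac\pi2\Big(\frac{\kappa^J}{J!}+C_J\epsilon\Big)^{1/J}A_1 .
$$
The factor is as small as we wish if $J$, and then $\rho$, are large. We combine this with~(\ref{rec}) for $j=2$, and with Landau's inequality $A_1^2\leq2A_0A_2$. The outcome is that for any $\theta>0$, and all large $\rho$, every weight with $A_0<\infty$ satisfies
\begin{equation}\label{slow}
A_1\leq\theta A_0,\qquad A_2+A_3\leq\theta A_1 .
\end{equation}
We take $\theta$ and $\epsilon$ small.

\medskip
\emph{Step 2: $w=O(r^{1/2-L})$.} Let $P=-\partial_r^2+\kappa/r^2$, whose kernel is spanned by $r^{L+1}$ and $r^{-L}$. Take $\omega=r^{1/2-L}+\mu r^{1/4}$ with $\mu>0$. Then $A_0<\infty$ and $P\omega\geq\omega/r^2$. At a fixed time, by~(\ref{Zbound}) and~(\ref{slow}),
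$$
|Pw|=|w_{tt}+r^{m-2}Z(\psi)|\leq\frac{A_0}2\,\frac\omega{r^2}\qquad\mbox{for }r\geq\rho .
$$
Since $w=o(r^{L+1})$, the maximum principle gives $|w|\leq(A_0/2+b)\,\omega$, where $b=\rho^{L-1/2}\sup_t|w(t,\rho)|$. Hence $A_0\leq2b$, and we let $\mu\to0$.

\medskip
\emph{Step 3: $w_t=0$.} Now take $\omega=r^{1/2-L}$, for which $A_0$ and $A_1$ are finite. Then $|w_t|\leq A_1r^{-L-1/2}$, and
$$
|Pw_t|\leq(\theta+C_1\epsilon)A_1r^{-L-5/2}.
$$
No non-zero element of the kernel of $P$ decays as fast as $w_t$. Therefore
$$
w_t(t,r)=-\frac1{2L+1}\int_r^\infty\Big(\frac{r'^{\,L+1}}{r^L}-\frac{r^{L+1}}{r'^{\,L}}\Big)Pw_t(t,r')\,dr' .
$$
This gives $A_1\leq C(\theta+C_1\epsilon)A_1$ with $C$ depending only on $L$. So $A_1=0$, and $w$ is static for $r\geq\rho$.

Finally, $Y$ is a Lipschitz function of $w$ away from $r=0$. Apply~(\ref{sideways}) and Gronwall's lemma to the difference of $w$ and any of its time translates. This shows that $w$ is static on $(r_0,\infty)$. The limits at infinity follow from $w=O(r^{1/4})$ and $w_r=O(r^{-3/4})$. $\blacksquare$

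\subsection{Static solutions are singular}

\begin{lem}\label{ode}
Let $\psi\not\equiv0$ be a static solution on $(0,\infty)$ such that $\psi$ and $r\psi_r$ tend to $0$ at infinity. Then $|\psi_r|\geq c\,r^{1-d}$ near $r=0$, for some $c>0$. In particular its energy near $0$ is infinite, and $r^{d-2}\psi$ does not tend to $0$ at the origin.
\end{lem}

\pf In the variable $x=\log r$, the equation is $\psi''+(d-2)\psi'=f(\psi)$. The quantity $H=\frac12\psi'^{\,2}-F(\psi)$ satisfies $H'=-(d-2)\psi'^{\,2}$ and tends to $0$ at $+\infty$. So $H>0$ for $x$ near $-\infty$. Since $F\geq0$, we have $\psi'^{\,2}\geq2H$ and $H'\leq-2(d-2)H$. Hence $\psi'^{\,2}\geq c^2e^{-2(d-2)x}$ near $-\infty$. $\blacksquare$

\section{Proof of Proposition~\ref{eventual}}\label{proofeventual}

We may assume that $\eta$ is small and, by scaling, that $R=1$. Suppose that the statement fails. Then for each $n$ there is a solution with $R_0\leq1$ and $E\leq1$, a time $t\geq n^2$ in its lifespan, and a radius $\rho$, such that
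$$
E(t,\rho)>\eta^2\rho^{d-2}.
$$
We call such a pair $(t,\rho)$ \emph{bad}. A bad pair has $\rho\leq\bar\rho=\eta^{-2/(d-2)}$. Passing to a subsequence, we may assume that $F$ is the same for all $n$.

\subsection{Choice of the point and of the scale}

If there is a bad pair $(t',\rho')$ with $\rho'\geq2\rho$ and $\max(0,t-n\rho')\leq t'\leq t$, we replace $(t,\rho)$ by it, and repeat. The radius at least doubles each time. So the process stops at some bad pair $(t_n,\rho_n)$, and the time has decreased by at most $2n\bar\rho$ in total. In particular $t_n\geq2n$ for large $n$.

Let $\psi_n(t,r)=\psi(t_n+\rho_nt,\rho_nr)$. It is a smooth solution on $[-T_n,0]$, where $T_n=t_n/\rho_n\to\infty$. Its local energy $E_n$ satisfies
\begin{align}
&E_n(0,1)>\eta^2,\label{bad}\\
&E_n(t,\rho)\leq\eta^2\rho^{d-2}\qquad\mbox{if $\rho\geq2$ and $\max(-T_n,-n\rho)\leq t\leq0$.}\label{good}
\end{align}
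Its data at $t=-T_n$ vanish for $r\geq T_n/(2n)$, whereas $r>T_n/n$ on $\mathcal{D}_n\cap\{t\leq-T_n\}$. So, extended by zero to the latter set, $\psi_n$ is a smooth solution on the closure of $\mathcal{D}_n$, with bounded support. By~(\ref{good}) and Lemma~\ref{amplitude}, $|\psi_n|\leq C\eta$ there. Lemma~\ref{regularity} gives
\begin{equation}\label{conormal}
|\partial_+^j\psi_n|\leq C_j\,\eta\,r^{-j}\qquad\mbox{if $r\geq\frac52$ and $-\frac{nr}2\leq t\leq0$.}
\end{equation}

\subsection{The limit has finite energy to emit}

By~(\ref{good}), the $\psi_n$ are locally bounded and equicontinuous on $\{t\leq0,\ r>0\}$. A subsequence converges locally uniformly to a solution, again denoted by $\psi$, which satisfies~(\ref{good}) for all $\rho\geq2$ and almost all $t\leq0$. By~(\ref{conormal}) and interpolation, $\partial_+^j\psi_n\to\partial_+^j\psi$ locally uniformly on $\{t\leq0,\ r\geq3\}$. As $\eta$ is small, Lemma~\ref{decay} applies:
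\begin{equation}\label{limdecay}
|w|+r|\partial_+w|\leq Cr^{1/4}\qquad\mbox{for }t\leq0,\ r\geq3 .
\end{equation}

For $t\leq0$, identity~(\ref{cone}) gives
\begin{equation}\label{balance}
E_n(0,3-t)=E_n(t,3)+\mathcal{F}_n(t),
\end{equation}
where
$$
\mathcal{F}_n(t)=\int_3^{3-t}\Big(\frac12(\partial_+\psi_n)^2+\frac{F(\psi_n)}{r^2}\Big)(t+r-3,r)\;r^{d-1}dr .
$$
The functions $\mathcal{F}_n$ converge locally uniformly to the same expression $\mathcal{F}$ formed with $\psi$. By~(\ref{limdecay}), the integrand of $\mathcal{F}$ is $O(r^{-3/2})$. Hence
$$
\limsup_{n\to\infty}E_n(0,\rho)\leq C\qquad\mbox{with $C$ independent of $\rho$.}
$$
Along a subsequence, $\partial_-w_n(0,\cdot)$ therefore converges weakly in $L^2_{loc}([3,\infty))$ to a function $G$, and
$$
G\in L^2(3,\infty).
$$
Integrate~(\ref{eqw}) along the rays. For $t\leq0$ and $r\geq3$ we obtain
\begin{equation}\label{rays}
\begin{split}
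\partial_+w(t,r)&=-\int_0^\infty Y(t-\sigma,r+\sigma)\,d\sigma,\\
\partial_-w(t,r)&=G(r-t)+\int_0^{-t}Y(t+\sigma,r+\sigma)\,d\sigma .
\end{split}
\end{equation}
The first formula uses~(\ref{limdecay}). The second holds almost everywhere, and is the limit of the same formula for $w_n$.

\subsection{The limit vanishes in the far past}

Consider the translates $\psi(t-\tau,r)$ as $\tau\to\infty$. They are locally bounded and equicontinuous on $\R\times(0,\infty)$. Let $\psi_*$ be a locally uniform limit of a sequence of them. It is a solution, and its energy in $\{r\leq2\}$ is bounded.

We have $|Y|\lesssim r^{-7/4}$ for $r\geq3$, and the translates of $G$ tend to $0$ in $L^2_{loc}$. So~(\ref{rays}) becomes~(\ref{nonrad}) in the limit. By Proposition~\ref{static}, $\psi_*$ is static. By Lemma~\ref{ode}, $\psi_*=0$.

Therefore, as $t\to-\infty$, $\psi(t,r)\to0$ locally uniformly in $r>0$. Interpolating with the bound on $\partial_+^2\psi$, we get $\partial_+\psi(t,r)\to0$ for each $r\geq3$. By dominated convergence,
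\begin{equation}\label{fluxzero}
\mathcal{F}(t)\longrightarrow0\qquad\mbox{as }t\to-\infty .
\end{equation}

\subsection{The contradiction}

It remains to exclude that energy stays hidden near $r=0$. Let $W\geq1$, $\tau>0$ and $I=[-\tau-W,-\tau]$. For large $n$, (\ref{good}) and Hardy's inequality give, on $I$,
\begin{equation}\label{hardy}
E_n(t,3)+\int_0^3\psi_n^2\,r^{d-3}dr\leq C .
\end{equation}
In particular the quantity $V$ in~(\ref{virial}), with $\rho=3$, is bounded. By~(\ref{cylinder}),
$$
\int_I(\partial_-\psi_n)^2(t,3)\,dt\leq C+\int_I(\partial_+\psi_n)^2(t,3)\,dt .
$$
Since $f$ is bounded, $F(\psi)+|\psi f(\psi)|\lesssim|\psi|$. Averaging~(\ref{virial}) over $I$, we obtain
$$
\frac1W\int_IE_n(t,3)\,dt\leq\frac CW+C\sup_{t\in I}\Big[\big(\psi_n^2+(\partial_+\psi_n)^2\big)(t,3)+\int_0^3|\psi_n|\,r^{d-3}dr\Big].
$$
By~(\ref{hardy}), the part $r\leq r_1$ of the last integral is $O(r_1^{(d-2)/2})$. So the supremum tends to $0$ if we let first $n\to\infty$ and then $\tau\to\infty$.

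On the other hand, (\ref{bad}) and~(\ref{balance}) give $\eta^2\leq E_n(t,3)+\mathcal{F}_n(t)$ on $I$. Average over $I$, take the same limits, and use~(\ref{fluxzero}). We find $\eta^2\leq C/W$, which is false for large $W$. This proves Proposition~\ref{eventual}.

\section{Proof of Proposition~\ref{small} and of Theorem~\ref{main}}

\subsection{Bounds on time derivatives}

We use the Kato smoothing estimate for the wave equation~\cite{KY,DA}. If $d\geq3$ and $U_{tt}-\Delta U=H$ on $I\times\R^d$, where $I=[t_1,t_2]$, then
\begin{equation}\label{kato}
\begin{split}
\|r^{-1}U\|_{L^2(I\times\R^d)}+\sup_I\|(U,U_t)&\|_{\dot H^{1/2}\times\dot H^{-1/2}}\\
&\lesssim\|(U,U_t)(t_1)\|_{\dot H^{1/2}\times\dot H^{-1/2}}+\|rH\|_{L^2(I\times\R^d)},
\end{split}
\end{equation}
with a constant independent of $I$.

Under the assumption of Proposition~\ref{small}, $\Psi$ is smooth and compactly supported in $x$ for $t\in[t_1,T)$. It solves
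$$
\Psi_{tt}-\Delta\Psi=-S,\qquad S=r^{-2}Z(\psi)\,\chi .
$$
For fixed $r$, the Gagliardo--Nirenberg inequality in the variable $t$ gives
\begin{equation}\label{moser}
\|\partial_t^jZ(\psi)\|_{L^2(I)}\leq C_j\,\delta_1\big(\|\partial_t^j\psi\|_{L^2(I)}+|I|^{-j}\|\psi\|_{L^2(I)}\big).
\end{equation}
By scaling, $C_j$ does not depend on $I$. Apply~(\ref{kato}) to $U=\partial_t^j\Psi$ for $j=0,\dots,2d+3$. If $\delta_1$ is small, the first term on the right of~(\ref{moser}) is absorbed. Letting $t_2\to T$, we get for these $j$
\begin{equation}\label{allj}
\begin{split}
&r^{-1}\partial_t^j\Psi,\ \ r\,\partial_t^jS\in L^2([t_1,T)\times\R^d),\\
&\sup_{[t_1,T)}\|(\partial_t^j\Psi,\partial_t^{j+1}\Psi)\|_{\dot H^{1/2}\times\dot H^{-1/2}}<\infty .
\end{split}
\end{equation}

\subsection{Global existence}

Suppose that $T<\infty$. Then $\psi=0$ for $r\geq R_1$, for some $R_1$. In this subsection, constants may depend on the solution but not on $t<T$.

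For $j\leq2d+1$, the function $y(r)=\partial_t^j\psi(\cdot,r)$, with values in $L^2(t_1,T)$, solves
$$
r^2y''+(d-1)ry'=r^2\partial_t^{j+2}\psi+\partial_t^jf(\psi).
$$
By~(\ref{allj}), both $y$ and the right-hand side are square integrable for $r^{d-3}dr$. The interior estimate for this equation on $[r,2r]$ gives $\|y(r)\|\lesssim r^{1-d/2}$. By the Sobolev embedding in $t$, we get $|\partial_t^{2d}\psi|\lesssim r^{1-d/2}$. Interpolating in $t$ with $|\psi|\leq\delta_1$,
\begin{equation}\label{psitt}
|\psi_{tt}|\lesssim r^{-1/2}\qquad\mbox{for }0<r\leq R_1 .
\end{equation}

At a fixed time, write the equation as
$$
-\psi_{rr}-\frac{d-1}r\psi_r+\frac k{r^2}\psi=-\psi_{tt}-\frac{Z(\psi)}{r^2},\qquad\psi(R_1)=0 .
$$
The Green function for bounded solutions, with respect to $dr'$, satisfies
$$
|\mathcal{G}(r,r')|+r|\partial_r\mathcal{G}(r,r')|\lesssim r'\min\Big(\frac r{r'},\frac{r'}r\Big),
$$
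with a constant independent of $R_1$. The quantity $B=\sup_rr^{-1/2}|\psi|$ is finite, and~(\ref{psitt}) gives $B\leq C+B/2$ if $\delta_1$ is small. So $|\psi|\lesssim r^{1/2}$.

Since $Z$ is cubic, the whole right-hand side is now $O(r^{-1/2})$. This gives $|\psi|\lesssim r$ and $|\psi_r|\lesssim1$. Interpolating with~(\ref{psitt}), $|\psi_t|\lesssim1$ as well. Thus the first derivatives of $u$ are bounded up to time $T$, which is a contradiction.

\subsection{Scattering}

Let $\mathcal{U}(t)$ be the free wave group. By~(\ref{kato}) and~(\ref{allj}), $\mathcal{U}(-t)(\Psi,\Psi_t)(t)$ converges in $\dot H^{1/2}\times\dot H^{-1/2}$ as $t\to\infty$. Its part with frequencies below any fixed $K$ therefore converges in $\dot H^1\times L^2$.

Let $P_K$ be the projection on frequencies above $K$. By~(\ref{allj}) with $j=1$,
$$
\|P_K\Psi_t\|_{L^2}+\|P_K\Psi_{tt}\|_{\dot H^{-1}}\lesssim K^{-1/2}.
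$$
Moreover $\Delta\Psi=\Psi_{tt}+S$, and by Hardy's inequality
$$
\|S\|_{\dot H^{-1}}\lesssim\|rS\|_{L^2}\lesssim\|\psi(t)\|_{L^\infty}^2E^{1/2}\longrightarrow0 .
$$
So $\limsup_{t\to\infty}\|P_K(\Psi,\Psi_t)\|_{\dot H^1\times L^2}\lesssim K^{-1/2}$. Hence the convergence holds in $\dot H^1\times L^2$, and Proposition~\ref{small} is proved.

\subsection{Proof of Theorem~\ref{main}}

By Proposition~\ref{eventual} and Lemma~\ref{amplitude}, for every small $\eta$ we have $|\psi|\leq C\eta$ when $C_\eta R\leq t<T$. Fix $\eta$ such that $C\eta\leq\delta_1$. If $T>C_\eta R$, Proposition~\ref{small} gives $T=\infty$. Letting then $\eta\to0$, we get $\|\psi(t)\|_{L^\infty}\to0$, and so the solution scatters.

\section{Proof of Theorem~\ref{dim3}}\label{proofdim3}

Now $w=r\psi$ and $Y=f(\psi)/r$, and finite energy implies $|\psi|\leq C\sqrt{E/r}$. We may assume that $\delta$ is small and that $I=[T_-,T_+]$ is compact. Define
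$$
G_+(a)=\partial_-w(T_+,T_+-a)\quad(a<T_+),\qquad G_-(a)=\partial_+w(T_-,a-T_-)\quad(a>T_-),
$$
and extend both functions by zero. By Hardy's inequality, $\|G_\pm\|_{L^2}^2\lesssim E$. Let $\mathcal{M}$ be the Hardy--Littlewood maximal function of $G_+^2+G_-^2$. Then $|\{\mathcal{M}>\epsilon\}|\lesssim E/\epsilon$. It is therefore enough to find $n=n(\delta)$ such that
\begin{equation}\label{claim}
\mathcal{M}(t)\leq n^{-2}\ \mbox{ and }\ \operatorname{dist}(t,\partial I)\geq n^2E\qquad\Longrightarrow\qquad\|\psi(t)\|_{L^\infty}\leq\delta .
\end{equation}

\subsection{Choice of the point and of the scale}

Suppose that for each $n$, (\ref{claim}) fails for some solution at some time $t_0$. Start from a point $(t_0,r)$ where $|\psi|>\delta$. Whenever the current point $(t,r)$ admits a point $(t',r')$ with
$$
|\psi(t',r')|>\delta,\qquad r'\geq2r,\qquad|t'-t|\leq nr',
$$
move to it. All these radii are $O(E/\delta^2)$. So we stop at a point $(t_n,r_n)$, and $|t_n-t_0|\leq2nr_n$.

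Translate and rescale this point to $(0,1)$. We obtain solutions $\psi_n$, on intervals which exhaust $\R$, such that
$$
|\psi_n(0,1)|>\delta,\qquad|\psi_n|\leq\delta\ \mbox{ for $r\geq2$, $|t|\leq nr$},\qquad\int_{-n}^nG_{\pm,n}^2\leq\frac6n .
$$

\subsection{The limit does not radiate}

We omit the index $n$ for a moment. For $r\geq2$ and $|t|\leq n$, set
$$
q(t,r)=\partial_-w(t,r)-G_+(t-r)=\int_0^{T_+-t}Y(t+\sigma,r+\sigma)\,d\sigma .
$$
On the ray of integration, $|\psi|\leq\delta$. Hence $|\partial_-Y|\lesssim(|\partial_-w|+\delta)(r+\sigma)^{-2}$ there, and $\partial_-w$ differs from its value at $\sigma=0$ by at most $C\delta\log(1+\sigma/r)$. It follows that
\begin{equation}\label{qeq}
|\partial_-q|\lesssim\frac{|q|+|G_+(t-r)|+\delta}r,\qquad|\partial_+q|=|Y|\lesssim\frac\delta r .
\end{equation}
Consider the segment $\{(t-\sigma,r+\sigma):0\leq\sigma\leq cr\}$, where $c$ is a small constant. Since $|w|\lesssim\delta r$ at both ends, the mean of $\partial_-w$ on it is $O(\delta)$. So the mean of $q$ is $O(\delta)+o(1)$. By~(\ref{qeq}), the oscillation of $q$ is at most $Cc\,(\sup|q|+\delta)+o(1)$. Thus $|q|\leq C\delta+o(1)$, locally uniformly as $n\to\infty$. Reversing time gives the same information on $\partial_+w-G_-(t+r)$.

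A subsequence of $w_n$ therefore converges locally uniformly on $\R\times[2,\infty)$. The derivatives converge in $L^2_{loc}$, also on the line $r=3$. The limit $w$ is a solution with
$$
|w|\leq\delta r,\qquad|\partial_\pm w|\lesssim\delta,\qquad|\partial_\pm^2w|\lesssim\delta/r .
$$
The last bound and~(\ref{eqw}) give
$$
\partial_\pm^2w=\mp\int_0^\infty\partial_\pm Y(t\mp\sigma,r+\sigma)\,d\sigma .
$$
By induction, $|\partial_\pm^j\psi|\leq C_j\delta r^{-j}$ for all $j$. Apply Lemma~\ref{decay} to all time translates of $\psi$, in both time directions. We get $|w|+r|\partial_\pm w|\leq Cr^{1/4}$ for $r\geq3$, and hence~(\ref{nonrad}). By Proposition~\ref{static}, $w$ is static. We extend it to a static solution on $(0,\infty)$, which is possible because $f$ is Lipschitz.

\subsection{The contradiction}

Formula~(\ref{sideways}) with $\rho=3$ and Gronwall's lemma show that $w_n\to w$ locally uniformly on $\R\times(0,3]$. In particular $|\psi(1)|\geq\delta$.

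Now write~(\ref{sideways}) for $w_n$ at $r=0$, where $w_n$ vanishes. At radius $r'$ the domain of integration has width $2r'$, while $|Y|\leq C/r'$. So dominated convergence applies. The limit of the right-hand side is the right-hand side for $w$ at $r=0$, which equals $\lim_{r\to0}w(r)$. Thus $r\psi(r)\to0$ at the origin, and Lemma~\ref{ode} forces $\psi\equiv0$. This contradicts $|\psi(1)|\geq\delta$, and proves~(\ref{claim}).

Finally, a topologically non-trivial solution has $\|\psi(t)\|_{L^\infty}\geq\bar\phi$ at all times. This gives the last assertion of Theorem~\ref{dim3}.

\end{document}
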